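\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[thm]{Remark}
\newtheorem{Question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Be}{\mathsf{Be}}
\newcommand{\rR}{r_{\R}}
\newcommand{\rC}{r_{\C}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\Sm}{\mathsf{Sm}}
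\newcommand{\veff}{\mathsf{veff}}
\newcommand{\HZ}{\mathsf{H}\Z}
\newcommand{\kgl}{\mathsf{kgl}}
\newcommand{\BGL}{\mathsf{BGL}}
\newcommand{\BSL}{\mathsf{BSL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\map}{\mathsf{map}}
\newcommand{\Spec}{\mathsf{Spec}}
\newcommand{\fib}{\mathsf{fib}}
\newcommand{\cof}{\mathsf{cof}}
\newcommand{\coker}{\mathsf{coker}}
\newcommand{\colim}{\mathsf{colim}}
\newcommand{\step}[2]{\par\smallskip\textbf{Step #1:} \emph{#2}}

\begin{document}

\title[Betti realization and vector bundles on real affine varieties]{The Betti realization of effective motivic spaces and vector bundles on real affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $C_2$-equivariant Betti realization computes the maps from a smooth real variety of dimension at most $q$ into a simply connected motivic space of weight at least $q\geq 2$. The error term is rational, and it vanishes if the target is torsion over $\C$. On a smooth real affine variety of dimension $d\geq 3$, we deduce a classification of vector bundles of rank $d-1$ by stable and topological data, and a necessary and sufficient condition for such a bundle to split off a trivial line. These are real forms of Suslin's cancellation conjecture and Murthy's splitting conjecture, with no hypothesis on the real locus. Along the way, we obtain a formula for the real realization of every very effective cover, and show that realization commutes with infinite loop spaces of very effective spectra.
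\end{abstract}
\keywords{Real Betti realization, effective motivic spectra, cancellation and splitting of projective modules.}

\maketitle
\tableofcontents

\section*{Introduction}

Complex conjugation acts on the complex points of a real variety, and its fixed locus is the space of real points. This construction extends to a functor $\Be$ from motivic spaces over $\R$ to $C_2$-spaces, and from motivic spectra to genuine $C_2$-spectra. Forgetting the action gives the complex realization $\rC$. Taking fixed points (geometric fixed points, for spectra) gives the real realization $\rR$.

Bannwart \cite{Ban} determined $\rR$ on several very effective spectra. Very effective Hermitian K-theory realizes to the connective L-theory of $\R$, while $\HZ$ and $\kgl$ realize to sums of shifts of $\HZ/2$. Such computations turn algebraic invariants into topological ones. This article goes in the other direction, and asks when the realization retains enough information to solve an algebraic problem. The answer is governed by effectiveness: the weight of the target should be at least the dimension of the source.

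For a pointed motivic space $Y$ over $\R$, let $\B Y$ be the motivic space
$$U\longmapsto \Map^{C_2}(U(\C),\Be Y).$$
Realization gives a map $Y\to\B Y$. Let $O(S^{p,q})$ be the class of weakly $S^{p,q}$-cellular spaces of \cite{ABH}, the unstable analog of $\Sigma^{p,q}\SH(\R)^\veff$.

\begin{introthm}[Theorem \ref{main}]\label{I1}
Let $q\geq 2$ and $Y\in O(S^{q+2,q})$, and let $U$ be a smooth real variety of dimension at most $q$.
\begin{enumerate}[label=(\roman*)]
\item On the small Nisnevich site of $U$, the fiber of $Y\to\B Y$ is connected, and its homotopy sheaves are sheaves of $\Q$-vector spaces.
\item If the homotopy sheaves of $Y_\C$ are torsion, then $\Map(U,Y)\to\Map^{C_2}(U(\C),\Be Y)$ is an equivalence.
\end{enumerate}
\end{introthm}

The bound on the dimension is sharp. Already for $U=\Spec(\R)$, the theorem shows that $\pi_n^{\A^1}(S^{p,q})(\R)$ is the direct sum of $\pi_n(S^{p-q})$ and a $\Q$-vector space, for all $n\geq1$, $q\geq 2$ and $p-q\geq2$.

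Our main applications concern vector bundles of rank $d-1$ on a smooth affine variety $X$ of dimension $d$. Over $\C$, two such bundles are isomorphic as soon as they are stably isomorphic, as conjectured by Suslin and proved by Fasel \cite{Fa}. Such a bundle splits off a trivial line as soon as its top Chern class vanishes, as conjectured by Murthy and proved by Asok, Bachmann and Hopkins \cite{ABH}. Both statements fail over $\R$. The next two theorems replace them.

\begin{introthm}[Theorem \ref{class} and Corollary \ref{cancel}]\label{I2}
Let $X$ be a smooth real affine variety of dimension $d$, and let $r\geq\max(d-1,2)$. Two vector bundles $V,V'$ of rank $r$ on $X$ are isomorphic if and only if there is an algebraic isomorphism $V\oplus\OO^m\cong V'\oplus\OO^m$, for some $m$, whose restriction to $X(\R)$ is isotopic to the stabilization of a topological isomorphism $V(\R)\cong V'(\R)$.

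Moreover, if $W$ is an algebraic bundle with $c_i(W)=0$ in $\CH^i(X)$ for all $i>r$, then every stable reduction of $W(\R)$ to rank $r$ comes from an algebraic bundle of rank $r$.
\end{introthm}

Below, a \emph{Real section} of $V(\C)$ is a continuous section over $X(\C)$ commuting with conjugation. We write $H^{p,i}$ for integral motivic cohomology and $H^{p,i}_\Br$ for the corresponding Bredon cohomology of $X(\C)$.

\begin{introthm}[Theorem \ref{split}]\label{I3}
Let $X$ and $r$ be as above, and let $V$ be a bundle of rank $r$ with $c_r(V)=0$ in $\CH^r(X)$. A nowhere vanishing Real section $s$ of $V(\C)$ determines a class
$$\delta(V,s)\in\coker\big(H^{2r-1,r}(X)\to H^{2r-1,r}_\Br(X)\big),$$
which vanishes if and only if $s$ is homotopic to a nowhere vanishing algebraic section.

If $r=d-1$ and $d\geq4$, then giving $s$ up to homotopy amounts to giving a nowhere vanishing section of $V(\R)$ up to homotopy, and
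$$H^{2r-1,r}_\Br(X)\cong H^{d-2}(X(\R);\Z/2)\oplus H^{d}(X(\R);\Z/2).$$
\end{introthm}

In rank $d$, splitting over $\R$ is detected by the top Chern class together with the topology of $V(\R)$; see \cite{BDM,AFL}. Asok, Fasel and Lerbet \cite{AFL} searched for the analogous statement in rank $d-1$. They showed, on threefolds, that the natural guesses are false. They also obtained splitting criteria when $X(\R)$ has small cohomological dimension or no compact component. Theorem \ref{I3} supplies the missing obstruction for arbitrary $X$. Cancellation in rank $d-1$ was studied by Banerjee, Fasel and Lerbet \cite{BFL} when $X(\R)$ is empty or has small cohomological dimension; see also \cite{Ler} for threefolds. Theorem \ref{I2} imposes no condition on $X(\R)$.

The proofs rest on two stable results. The first one also gives a general formula for the kind of realization computed in \cite{Ban}.

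\begin{introthm}[Theorem \ref{stable} and Corollary \ref{formula}]\label{I4}
If $E\in\SH(\R)$ is $q$-effective and $U$ is smooth of dimension at most $q$, then the fiber of $E(U)\to\map^{C_2}(\Sigma^\infty_+U(\C),\Be E)$ is rational. For every $E\in\SH(\R)$, there is a cofiber sequence
$$(\tau_{\geq0}E(\C))_{hC_2}\longrightarrow\tau_{\geq0}E(\R)\longrightarrow\rR(\tilde f_0E).$$
\end{introthm}

\begin{introthm}[Theorem \ref{loops}]\label{I5}
If $E\in\SH(\R)$ is very effective, then $\Be(\Omega^\infty E)\simeq\Omega^\infty\Be(E)$.
\end{introthm}

For $U$ a point, the first assertion of Theorem \ref{I4} is the real analog of Levine's extension \cite[Thm.\ 7.1]{Le2} of the Suslin--Voevodsky theorem \cite{SV}. Heller and Ormsby proved it for torsion motives, and noted that the failure of slice convergence over $\R$ kept them from treating all effective spectra \cite[Thm.\ 4.19 and above]{HO}. Related comparisons are known for cellular spectra \cite{BS} and for Hermitian K-theory \cite{KSW}. Unstably, the closest precedent we know of is the \'etale rigidity theorem of Mattis \cite{Ma}.

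\medskip
\textbf{Strategy of the proofs.} For Theorem \ref{I4}, we treat separately the spectra on which $\rho$ is invertible and those on which it is nilpotent. The former are topological by \cite{Ba2}. For the latter, the slice filtration is separated by \cite{BEO}, and we can follow Levine's method. A similar division is used in \cite{ABH}. Theorem \ref{I5} then follows from rigidity, by an argument modeled on Suslin's computation of the K-theory of $\R$ and $\C$ \cite{Su}. The motivic Freudenthal theorem resolves a space by infinite loop spaces of no smaller weight, and this gives Theorem \ref{I1}.

For vector bundles, the key point is that the fiber of $\A^j\smallsetminus0\to K(\Z(j),2j-1)$ has weight $j+1$ and is torsion over $\C$. In dimension at most $j+1$, it is therefore purely topological. We never need to compute its homotopy sheaves.

\medskip
\textbf{Organization of the article.} Section \ref{S1} collects facts about effectiveness and realization. Section \ref{S2} proves Theorems \ref{I4} and \ref{I5}, Section \ref{S3} proves Theorem \ref{I1}, and Section \ref{S4} treats vector bundles. An index of notation follows.

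\medskip
\textbf{Conventions and prerequisites}
\begin{itemize}[leftmargin=*]
\item All categories are $\infty$-categories. Varieties are quasi-projective and possibly disconnected, and $\Sm_k$ is the category of smooth $k$-varieties. The base field is $\R$ unless stated otherwise.
\item We write $Y(U)$ for the mapping space, and $E(U)$ for the mapping spectrum, out of $U$. For a field $K$, we abbreviate $E(\Spec(K))$ to $E(K)$. Connectivity of motivic spaces refers to Nisnevich homotopy sheaves.
\item The map $\Spec(\C)\to\Spec(\R)$ is called $e$, and a subscript $\C$ denotes base change along it.
\item We write $\omega^\infty E$ for the presheaf of spectra $U\mapsto E(U)$.
\end{itemize}

\section{Preliminaries}\label{S1}

\subsection{Recollections about effectiveness}

As usual, $f_q$, $s_q$ and $\tilde f_0$ denote the effective covers, the slices and the very effective cover, and $\rho:\unit\to\Gm$ is given by $-1$. We use three standard facts.
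\begin{itemize}[leftmargin=*]
\item If $E$ is connective in the homotopy t-structure, then $f_qE\in\Sigma^{q,q}\SH(\R)^\veff$ \cite[Prop.\ 4]{Ba1}.
\item We have $s_0\unit\simeq\HZ$, and every slice is an $\HZ$-module \cite{Le1,Pe}.
\item The rationalization splits as $E_\Q=E_\Q^+\oplus E_\Q^-$. The first summand satisfies \'etale descent. The second is $\rho$-periodic, is killed by $h=1+\langle-1\rangle$, and vanishes over $\C$; see \cite[\S16.2]{CD} and \cite{Ba2}.
\end{itemize}

The class $O(S^{p,q})$ is the smallest class of pointed motivic spaces that contains all $S^{p,q}\wedge U_+$ and is closed under colimits and cofiber extensions. It contains $O(S^{p+1,q})$ and $O(S^{p+1,q+1})$. Its members are $(p-q-1)$-connected, and their suspension spectra lie in $\Sigma^{p,q}\SH(\R)^\veff$.

\begin{thm}[{\cite[Thm.\ 1]{ABH}}]\label{freud}
Over a field of characteristic $0$, let $Y\in O(S^{p,q})$ with $p-q\geq2$ and $q\geq2$. Then the fiber of $Y\to\Omega^{2,1}\Sigma^{2,1}Y$ lies in $O(S^{a,2q})$, where $a=\min(2p-1,p+2q-1)$.
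\end{thm}

To iterate this theorem, we allow loop spaces. For $q,c\geq2$, put
$$\W_q(c):=\{\Omega^{2w,w}Z\mid w\geq0,\ Z\in O(S^{c+q+2w,\,q+w})\}.$$
This class shrinks as $q$ or $c$ grows. Its members are $(c-1)$-connected, because $\Gm$-loops preserve connectivity \cite[Thm.\ 6.13]{Mo}.

\begin{Lemma}\label{tower}
For $Y\in\W_q(c)$, there is a sequence $Y=Y_0\to Y_1\to\cdots$ such that
\begin{enumerate}[label=(\roman*)]
\item its colimit is $\Omega^\infty E$ for some $E\in\Sigma^{c+q,q}\SH(\R)^\veff$;
\item the fiber of $Y_n\to Y_{n+1}$ lies in $\W_{2q}(c+n+1)$.
\end{enumerate}
If $Y\in O(S^{c+q,q})$, we can take $Y\to\Omega^\infty E$ to be the unit $Y\to\Omega^\infty\Sigma^\infty Y$.
\end{Lemma}
\begin{proof}
Write $Y=\Omega^{2w,w}Z$ as in the definition. Put $v=w+n$ and $Y_n=\Omega^{2v,v}\Sigma^{2n,n}Z$. Then (i) holds with $E=\Sigma^{-2w,-w}\Sigma^\infty Z$.

We have $\Sigma^{2n,n}Z\in O(S^{c+q+2v,q+v})$. By Theorem \ref{freud}, the fiber of $Y_n\to Y_{n+1}$ is $\Omega^{2v,v}Z'$, where $Z'\in O(S^{b+2q+2v,\,2q+2v})$ and
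$$b=\min(2c+2v-1,\ c+q+2v-1)\geq c+2v+1.$$
Hence $Z'\in O(S^{(c+v+1)+2q+2v,\,2q+v})$, and the fiber lies in $\W_{2q}(c+v+1)\subseteq\W_{2q}(c+n+1)$.
\end{proof}

\subsection{Recollections about equivariant Betti realization}

On motivic spaces, $\Be$ preserves colimits and finite products. On motivic spectra, it preserves colimits and is symmetric monoidal \cite[\S4]{HO}. In both cases, let $\Be_*$ be its right adjoint, and put
$$\B:=\Be_*\Be,\qquad\D:=\fib(\mathsf{id}\to\B).$$
Stably, $\Be$ preserves compact objects, so $\B$ and $\D$ preserve colimits. They are also compatible with the action of $\pi_0\unit(\R)$, and therefore commute with $(-)^\pm_\Q$.

\begin{Lemma}\label{fibseq}
Let $F\to Y\to Z$ be a fiber sequence of pointed motivic spaces with $Z$ connected. Then $\Be$ and $\B$ send it to a fiber sequence. Moreover, $\rC$ and $\rR$ preserve $n$-connected pointed spaces for all $n\geq0$.
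\end{Lemma}
\begin{proof}
Put $G=\Omega Z$. Then $Z$ and $Y$ are the geometric realizations of the bar constructions $G^\bullet$ and $G^\bullet\times F$. Since $\Be$ preserves finite products and colimits, $\Be G$ is a group object, $\Be Z$ is its classifying space, and $\Be Y$ is the homotopy quotient of $\Be F$. This proves the first claim. The second follows by induction on $n$ from $\Be Z\simeq B(\Be\,\Omega Z)$.
\end{proof}

The next lemma is the equivariant form of the Andreotti--Frankel theorem.

\begin{Lemma}\label{cells}
If $X$ is smooth and affine of dimension $d$, then $X(\C)$ is equivariantly homotopy equivalent to a finite $C_2$-CW complex of dimension at most $d$.
\end{Lemma}
\begin{proof}
Embed $X$ in an affine space. The function $|z|^2$ on $X(\C)$ is proper, invariant and strictly plurisubharmonic. Being semialgebraic, it has compact critical locus. A small invariant perturbation with compact support makes it a Morse function \cite{Wa} and preserves the first three properties. Strict plurisubharmonicity bounds the indices by $d$. So $X(\C)$ is built from finitely many equivariant handles, whose cores are induced from disks of representations of dimension at most $d$.
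\end{proof}

Put $H^{p,i}_\Br(X):=\pi_0(\B\Sigma^{p,i}\HZ)(X)$. By \cite[Thm.\ 4.17]{HO}, this is the Bredon cohomology of $X(\C)$ with coefficients $\underline{\Z}$ in degree $(p-i)+i\sigma$.

\begin{Lemma}\label{geom}
Let $X$ be smooth and affine of dimension $d$, let $E$ be very effective, and let $p>d$. Then $\pi_0(\B\Sigma^{p,i}E)(X)\cong(\rR E)^{p-i}(X(\R))$. This group is finite for $E=\HZ$ and $E=\kgl$, and
$$H^{p,i}_\Br(X)\cong\bigoplus_{m\geq0}H^{p-i+2m}(X(\R);\Z/2).$$
\end{Lemma}
\begin{proof}
Let $M$ be the $C_2$-spectrum of maps from $\Sigma^\infty_+X(\C)$ to $\Be\Sigma^{p,i}E$. By Lemma \ref{cells}, its underlying spectrum is $(p-d)$-connective, so $M_{hC_2}$ is $1$-connective. Isotropy separation gives $\pi_0M^{C_2}\cong\pi_0\Phi^{C_2}M$. As $X(\C)$ is finite, $\Phi^{C_2}M\simeq\map(\Sigma^\infty_+X(\R),\Sigma^{p-i}\rR E)$. Finally, by \cite{Ban},
$$\rR\HZ\simeq\bigoplus_{m\geq0}\Sigma^{2m}\HZ/2\qquad\text{and}\qquad\rR\kgl\simeq\bigoplus_{m\geq0}\Sigma^{4m}\HZ/2.\qedhere$$
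\end{proof}

\section{The realization of effective motivic spectra}\label{S2}

\subsection{Comparison of sections}

We need the following three results.
\begin{enumerate}[label=(\alph*)]
\item The functor $\rR$ restricts to an equivalence from $\rho$-periodic spectra in $\SH(\R)$ to spectra \cite[Thm.\ 35]{Ba2}.
\item For $Y$ smooth projective over $\R$ and $n\geq2$, the map $E(\R)\to(\Be E)^{C_2}$ is an equivalence for $E=\HZ/n\wedge\Sigma^\infty_+Y$ \cite[Thm.\ 4.19]{HO}.
\item If $E\in\SH(\R)$ is bounded below and killed by a power of $\rho$, and $\ell$ is a prime, then the slice filtration on the homotopy groups of $E/\ell$ is separated \cite[Thm.\ 1.1]{BEO}.
\end{enumerate}

\begin{thm}\label{stable}
Let $q\geq0$, let $E\in\SH(\R)$ be $q$-effective, and let $U$ be smooth of dimension at most $q$. Then
$$\D E(U)\longrightarrow\D(E_\Q^+)(U)$$
is an equivalence. In particular, $\pi_*\D E(U)$ is a $\Q$-vector space, it maps isomorphically onto $(\pi_*\D E(U_\C))^{C_2}$, and it vanishes if $E_\Q^+=0$.
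\end{thm}
\begin{proof}
The last sentence follows from the first one and \'etale descent for $\D(E_\Q^+)=(\D E)^+_\Q$. Write $D(E):=\D E(\R)$; this functor preserves colimits.

\step{1}{$D$ vanishes on $\rho$-periodic spectra.} The map $\rho$ realizes to the inclusion $S^0\to S^\sigma$. So if $E$ is $\rho$-periodic, then $(\Be E)^{C_2}\simeq\rR E$, and we conclude by (a).

\step{2}{$D$ vanishes on effective $\HZ$-modules $M$ killed by an integer $n\geq2$.} Such an $M$ is a retract of $\HZ/n\wedge M$. By resolution of singularities, $M$ lies in the localizing subcategory generated by smooth projective varieties. Now apply (b).

\step{3}{Let $E$ be effective, bounded below and killed by a power of $\rho$, and let $\ell$ be a prime. Then $\pi_iD(E/\ell)$ is a quotient of $\pi_{i+1}(\Be E/\ell)^{C_2}$.} By Step 2, $D$ vanishes on the slices of $E/\ell$. Thus $D(f_m(E/\ell))\to D(E/\ell)$ is an equivalence for every $m\geq0$. The image of $\pi_iD(E/\ell)$ in $\pi_i(E/\ell)(\R)$ therefore lies in every stage of the slice filtration, and it is zero by (c). The claim follows from the long exact sequence.

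\step{4}{Let $C=\cof(\rho:\unit\to\Gm)$. Then $D(E\wedge C/\ell)=0$ for all effective $E$.} We may assume that $E=\Sigma^\infty_+Y$. Step 2, applied to the spectra $s_mE\wedge C/\ell$, gives
$$D(E\wedge C/\ell)\simeq D(f_mE\wedge C/\ell)\qquad\text{for all }m\geq0.$$
A power of $\rho$ kills $C$, since $C$ is compact and $C[\rho^{-1}]=0$. So Step 3 applies to $f_mE\wedge C$. As $\Be C\simeq\Sigma(C_2)_+$, it shows that $\pi_iD(E\wedge C/\ell)$ is a quotient of $\pi_i(\rC(f_mE)/\ell)$. But $f_mE\in\Sigma^{m,m}\SH(\R)^\veff$, so $\rC(f_mE)$ is $m$-connective. Take $m>i$.

\step{5}{The theorem holds for $q=0$ and $U=\Spec(\R)$.} The cofiber of $E\to E[\rho^{-1}]$ is a colimit of finite extensions of the spectra $\Gm^{\wedge j}\wedge E\wedge C$ with $j\geq0$. Steps 1 and 4 give $D(E/\ell)=0$ for every prime $\ell$. Hence $D(E)\simeq D(E_\Q)$, and $D(E_\Q^-)=0$ by Step 1.

\step{6}{The general case.} Choose a smooth projective compactification of $U$ whose boundary has strict normal crossings. The Gysin triangles show that $\Sigma^\infty_+U$ is built by finitely many cofiber sequences from Thom spectra of bundles $N$ on smooth projective varieties $Z$ with $\mathsf{rk}\,N+\dim Z\leq q$. Such a Thom spectrum is dualizable, and its dual is the Thom spectrum of $-N-T_Z$. By Mayer--Vietoris, this dual is $(-q)$-effective. So $\Sigma^\infty_+U$ has a $(-q)$-effective dual $U^\vee$, and $U^\vee\wedge E$ is effective. Since $\Be$ is symmetric monoidal, $\D E(U)\simeq D(U^\vee\wedge E)$, and Step 5 applies.
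\end{proof}

\begin{Cor}\label{formula}
For effective $E\in\SH(\R)$, there is a natural cofiber sequence $E(\C)_{hC_2}\to E(\R)\to\rR E$, whose first map is the transfer. For arbitrary $E$, there is a natural cofiber sequence
$$(\tau_{\geq0}E(\C))_{hC_2}\to\tau_{\geq0}E(\R)\to\rR(\tilde f_0E).$$
\end{Cor}
\begin{proof}
Let $E$ be effective, and let $E'$ be the cofiber of $(\Sigma^\infty_+\Spec(\C)\wedge E)_{hC_2}\to E$. It is effective and vanishes over $\C$, so $(E')^+_\Q=0$. Theorem \ref{stable} gives
$$E'(\R)\simeq(\Be E')^{C_2}=(\widetilde{E}C_2\wedge\Be E)^{C_2}=\rR E.$$
By self-duality of $\Sigma^\infty_+\Spec(\C)$, the spectrum $E'(\R)$ is the cofiber of the transfer. The second claim follows because $(\tilde f_0E)(K)\simeq\tau_{\geq0}E(K)$ for $K=\R,\C$.
\end{proof}

\subsection{Infinite loop spaces}

For $K\in\{\R,\C\}$, let $|-|_K$ be the colimit-preserving functor from presheaves of spectra on $\Sm_K$ to spectra with $|\Sigma^\infty_+Y|_K=\Sigma^\infty_+Y(K)$. Its right adjoint sends $T$ to $Y\mapsto\map(\Sigma^\infty_+Y(K),T)$. Realizing a map $\Sigma^\infty_+Y\to E$ and restricting it to $Y(K)$ defines, by adjunction, natural maps
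$$\theta_\R:|\omega^\infty E|_\R\to(\Be E)^{C_2}\quad(E\in\SH(\R)),\qquad\theta_\C:|\omega^\infty E|_\C\to\rC E\quad(E\in\SH(\C)).$$

\begin{Lemma}\label{rigid}
The functor $|-|_K$ inverts $\A^1$-equivalences, and $|-|_\C$ inverts \'etale-local equivalences. If $E\in\SH(K)$ is killed by a nonzero integer or by $h$, then the natural map $E(K)\to|\omega^\infty E|_K$ is an equivalence.
\end{Lemma}
\begin{proof}
The first claim holds since $\A^1(K)$ is contractible. Give $\Sm_K$ the topology $\tau$ whose covers are the \'etale families that are jointly surjective on $K$-points. On $K$-points, such a cover is a surjective local homeomorphism. Hence $Y\mapsto\map(\Sigma^\infty_+Y(K),T)$ is a $\tau$-sheaf for every spectrum $T$ \cite{DI}. It is bounded above if $T$ is, and in general it is the limit of the sheaves attached to the Postnikov truncations of $T$. So it is hypercomplete, and $|-|_K$ inverts every map inducing isomorphisms on $\tau$-homotopy sheaves. For $K=\C$, all \'etale covers are $\tau$-covers, which gives the second claim.

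Now suppose that $E$ is killed by an element of $GW(K)$ of nonzero rank. The rigidity theorem of Ananyevskiy and Druzhinin \cite{AD} says that $E(\OO^h_{Y,y})\to E(K)$ is an equivalence for all $Y\in\Sm_K$ and $y\in Y(K)$. Consider the map from the constant presheaf $E(K)$ to $\omega^\infty E$. By rigidity, each homotopy class of its cofiber over $Y$ vanishes on an \'etale neighborhood of each $K$-point, hence on a $\tau$-cover. So $|-|_K$ inverts this map.
\end{proof}

\begin{thm}\label{loops}
The maps $\theta_\R$ and $\theta_\C$ are equivalences on effective spectra. If $E\in\SH(\R)$ is very effective, then the natural map $\Be(\Omega^\infty E)\to\Omega^\infty\Be(E)$ is an equivalence. Consequently, $\B\Omega^\infty E\simeq\Omega^\infty\B E$.
\end{thm}
\begin{proof}
The source and target of $\theta_K$ preserve colimits. For the first assertion, it is thus enough to treat $E/\ell$, $E_\Q^-$ and $E_\Q^+$ for effective $E$.

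\step{1}{The spectra $E/\ell$ and $E_\Q^-$.} Let $E'$ be one of them. By Lemma \ref{rigid}, $\theta_K$ identifies with $E'(\R)\to(\Be E')^{C_2}$ or with $E'(\C)\to\rC E'$. The former is an equivalence by Theorem \ref{stable}. Over $\C$ only the torsion case occurs, and the latter map is then an equivalence by \cite[Thm.\ 7.1]{Le2}.

\step{2}{Rational spectra over $\C$.} We may take $E=(\Sigma^\infty_+Y)_\Q$. The rationalization of $\SH(\C)$ is $\mathsf{DM}(\C,\Q)$ \cite{CD}. By Voevodsky's cancellation theorem, $\omega^\infty E$ is then the $\A^1$-local complex underlying the effective motive of $Y$. Ayoub proves that adding transfers is an equivalence $\mathsf{DA}^{\mathsf{eff},\text{\'et}}(\C,\Q)\simeq\mathsf{DM}^{\mathsf{eff}}(\C,\Q)$ \cite[Thm.\ B.1]{Ay}. Thus the map of presheaves $(\Sigma^\infty_+Y)_\Q\to\omega^\infty E$ is an $(\A^1,\text{\'etale})$-local equivalence, and $|-|_\C$ inverts it by Lemma \ref{rigid}. Its composite with $\theta_\C$ is the identity of $(\Sigma^\infty_+Y(\C))_\Q$.

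\step{3}{The spectrum $E_\Q^+$ over $\R$.} It is a retract of $e_*E'$, where $E'=e^*E_\Q^+$. The inclusion of the real points and the counit $e^*e_*\to\mathsf{id}$ give maps
$$|e_*F|_\R\to|e^*e_*F|_\C\to|F|_\C,\qquad(\Be\,e_*E')^{C_2}\to\rC(e^*e_*E')\to\rC E',$$
for any presheaf of spectra $F$ on $\Sm_\C$. For $F=\omega^\infty E'$, they are compatible with $\theta_\R$ and $\theta_\C$.

The first composite is an equivalence. Indeed, on presheaves $e_*$ preserves colimits, and it sends a variety $Z$ to its Weil restriction, whose space of real points is $Z(\C)$. The second composite is an equivalence because $e_*\simeq e_\sharp$, so that $\Be\,e_*E'$ is induced from $\rC E'$. Hence this case follows from Step 2.

\step{4}{Passing to spaces.} Let $E$ be very effective. The spaces $\Omega^\infty\Sigma^nE$ are connected for $n\geq1$. By Lemma \ref{fibseq}, the spaces $\rR(\Omega^\infty\Sigma^nE)$, $n\geq0$, form an $\Omega$-spectrum. This spectrum is $|\omega^\infty E|_\R$, because $\omega^\infty E=\colim_n\Sigma^{-n}\Sigma^\infty\Omega^\infty\Sigma^nE$ as presheaves. So on fixed points, the map in the statement is $\Omega^\infty\theta_\R$. Likewise, on underlying spaces it is $\Omega^\infty\theta_\C$.
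\end{proof}

\section{The realization of effective motivic spaces}\label{S3}

\subsection{Admissible spaces}

A \emph{$q$-point} is the henselization $S$ of a smooth real variety of dimension at most $q$ at an arbitrary point. Presheaves are evaluated on $S$ by taking the colimit over affine \'etale neighborhoods. The scheme $S_\C$ is a disjoint union of one or two $q$-points. The Nisnevich topos of a variety is hypercomplete, so equivalences on smooth varieties of dimension at most $q$ can be checked on $q$-points.

\begin{Def}
Let $m\geq1$. A simply connected pointed motivic space $Y$ is \emph{$(q,m)$-admissible} if the following holds for every $q$-point $S$. The space $\B Y(S)$ is simply connected, and the map
$$\lambda_j:\pi_j\D Y(S)\longrightarrow(\pi_j\D Y(S_\C)\otimes\Q)^{C_2}$$
is bijective for $1\leq j<m$ and surjective for $j=m$. We call $Y$ \emph{$q$-admissible} if it is $(q,m)$-admissible for all $m$.
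\end{Def}

Since $Y(S)$ and $\B Y(S)$ are simply connected, $\D Y(S)$ is connected with abelian fundamental group. The target of $\lambda_j$ therefore makes sense.

\begin{Lemma}\label{adm}
\begin{enumerate}[label=(\roman*)]
\item In a fiber sequence $F\to Y\to Z$, if $F$ and $Z$ are $(q,m)$-admissible, then so is $Y$.
\item Every $(m+q+1)$-connected space is $(q,m)$-admissible.
\item If $E\in\Sigma^{q+2,q}\SH(\R)^\veff$, then $\Omega^\infty E$ is $q$-admissible.
\item Let $Y_0\to Y_1\to\cdots$ have colimit $\Omega^\infty E$, with $E$ as in (iii). Suppose that the fibers of $Y_n\to Y_{n+1}$ are $(q,m)$-admissible and that their connectivity tends to infinity. Then $Y_0$ is $(q,m)$-admissible.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) By Lemma \ref{fibseq}, $\B$ and $\D$ preserve the fiber sequence. So $Y$ and $\B Y(S)$ are simply connected. The functor $(-\otimes\Q)^{C_2}$ is exact, and the claim about $\lambda_j$ follows from the five lemma.

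(ii) By Lemmas \ref{fibseq} and \ref{cells}, $\B Y(S)$ is $(m+1)$-connected. So $\D Y(S)$ is $m$-connected for every $q$-point $S$.

(iii) The spectrum $E(S)$ is $2$-connective. So is $\B E(S_\C)$, by Lemma \ref{cells}, because $\rC E$ is $(q+2)$-connective. Hence $\D E(S_\C)$ is $1$-connective. By Theorem \ref{stable}, its homotopy groups are rational, with $C_2$-invariants $\pi_*\D E(S)$. Thus $\D E(S)$ is $1$-connective, and $\B E(S)$ is $2$-connective. Theorem \ref{loops} identifies $\B\Omega^\infty E$ and $\D\Omega^\infty E$ with $\Omega^\infty\B E$ and $\Omega^\infty\D E$, which proves the claim.

(iv) For large $N$, the fiber of $Y_N\to\Omega^\infty E$ is $(m+q+1)$-connected. So $Y_N$ is $(q,m)$-admissible by (i)--(iii). Now apply (i) successively to $Y_{N-1},\dots,Y_0$.
\end{proof}

\begin{Prop}\label{Wadm}
For $q\geq2$, every space in $\W_q(2)$ is $q$-admissible.
\end{Prop}
\begin{proof}
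Fix $m$. We show by descending induction on $c\geq2$ that the spaces in $\W_q(c)$ are $(q,m)$-admissible. For $c\geq m+q+2$, this is Lemma \ref{adm}(ii). In general, the fibers in the sequence of Lemma \ref{tower} lie in $\W_{2q}(c+n+1)\subseteq\W_q(c+1)$. The induction hypothesis then allows us to apply Lemma \ref{adm}(iv).
\end{proof}

\begin{Prop}\label{exact}
If $Y$ is $q$-admissible and $Y_\C$ has torsion homotopy sheaves, then $Y(U)\to\B Y(U)$ is an equivalence for every smooth $U$ of dimension at most $q$.
\end{Prop}
\begin{proof}
The stalks of $Y_\C$ are simply connected with torsion homotopy groups, so $(\Sigma^\infty Y_\C)_\Q=0$. Hence the simply connected space $\rC Y$ is rationally acyclic, and its homotopy groups are torsion.

Let $S$ be a $q$-point. The space $\B Y(S_\C)$ is a filtered colimit of spaces of maps from finite complexes to $\rC Y$, so its homotopy groups are torsion. The same holds for $Y(S_\C)$, and hence for $\D Y(S_\C)$. By admissibility, $\D Y(S)$ is contractible. As $\B Y(S)$ is connected, $Y(S)\to\B Y(S)$ is an equivalence.
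\end{proof}

\subsection{The comparison theorem}

\begin{thm}\label{main}
Let $q\geq2$ and $Y\in O(S^{q+2,q})$, and let $U$ be smooth of dimension at most $q$. On the small Nisnevich site of $U$, the sheaf $\D Y$ is connected and its homotopy sheaves are sheaves of $\Q$-vector spaces. If $Y_\C$ has torsion homotopy sheaves, then $Y(U)\simeq\Map^{C_2}(U(\C),\Be Y)$.
\end{thm}
\begin{proof}
We have $Y\in\W_q(2)$, so Propositions \ref{Wadm} and \ref{exact} apply.
\end{proof}

\begin{Cor}
For $q\geq2$, $p-q\geq2$ and $n\geq1$, the group $\pi_n^{\A^1}(S^{p,q})(\R)$ is the direct sum of $\pi_n(S^{p-q})$ and a $\Q$-vector space.
\end{Cor}
\begin{proof}
By Theorem \ref{main}, the fiber of $S^{p,q}(\R)\to\rR S^{p,q}=S^{p-q}$ has rational homotopy groups. The map $\rho^q:S^{p-q}\to S^{p,q}$ provides a section.
\end{proof}

\begin{Rmk}
The dimension bound cannot be improved. Take $Y=K(\Z/\ell(q),2q)$, and let $U=(\Gm)^{q+1}_\C$, viewed as a real variety. Then $\pi_{q-1}Y(U)=H^{q+1,q}(U;\Z/\ell)=0$, whereas $\pi_{q-1}\B Y(U)=H^{q+1}((\C^\times)^{q+1};\Z/\ell)\neq0$.
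\end{Rmk}

\subsection{Punctured affine spaces}

For $j\geq2$, the unit of $\HZ$ defines a map $\A^j\smallsetminus0\simeq S^{2j-1,j}\to K(\Z(j),2j-1)$. Let $F_j$ be its fiber. Over a field that is not formally real, this map is a rational $\A^1$-equivalence \cite[Thm.\ 5.3.3]{AFH}. So $(F_j)_\C$ has torsion homotopy sheaves.

\begin{Prop}\label{Fj}
For $j\geq2$, the map $F_j\to\B F_j$ is an equivalence on smooth varieties of dimension at most $j+1$.
\end{Prop}
\begin{proof}
\textbf{Step 1:} \emph{Let $Y\in O(S^{j+2,j})$, and let $\Sigma^\infty Y\to H$ be a map whose fiber $E$ lies in $\Sigma^{j+3,j+1}\SH(\R)^\veff$. Then the fiber of $Y\to\Omega^\infty H$ is $(j+1)$-admissible.} Take the sequence $(Y_n)$ of Lemma \ref{tower} with colimit $\Omega^\infty\Sigma^\infty Y$, and put $Y_n'=\fib(Y_n\to\Omega^\infty H)$. The colimit of the $Y'_n$ is $\Omega^\infty E$. The fiber of $Y'_n\to Y'_{n+1}$ is that of $Y_n\to Y_{n+1}$, and it lies in $\W_{2j}(n+3)\subseteq\W_{j+1}(2)$. We conclude by Proposition \ref{Wadm} and Lemma \ref{adm}(iv).

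\step{2}{The case $j\geq3$.} Take $Y=S^{2j-1,j}$ and $H=\Sigma^{2j-1,j}\HZ$. Then $E=\Sigma^{2j-1,j}f_1\unit$ lies in $\Sigma^{2j,j+1}\SH(\R)^\veff$. As $2j\geq j+3$, Step 1 shows that $F_j$ is $(j+1)$-admissible, and Proposition \ref{exact} applies.

\step{3}{The case $j=2$.} We deloop $\A^2\smallsetminus0\simeq\SL_2$. The bar filtration of $\BSL_2$ has quotients $\Sigma^n\SL_2^{\wedge n}\simeq S^{4n,2n}$ for $n\geq1$, so $\BSL_2\in O(S^{4,2})$. Motivic cohomology of weight $2$ vanishes on $4$-effective spectra. Hence the fundamental class of the bottom cell extends to a map $\Sigma^\infty\BSL_2\to\Sigma^{4,2}\HZ$. The fiber of this map is an extension of $\Sigma^\infty(\BSL_2/S^{4,2})$ by $\Sigma^{4,2}f_1\unit$, so it lies in $\Sigma^{5,3}\SH(\R)^\veff$.

By Step 1, $F'=\fib(\BSL_2\to K(\Z(2),4))$ is $3$-admissible. Since $\Omega F'\simeq F_2$, Proposition \ref{exact} applies to $F'$. Finally, $\B F_2\simeq\Omega\B F'$ by Lemma \ref{fibseq}.
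\end{proof}

\begin{Cor}\label{cart}
Let $Y\to Z$ be a pointed map with $Z$ connected and fiber $F_j$. Then
$$Y(U)\simeq Z(U)\times_{\B Z(U)}\B Y(U)$$
for every smooth $U$ of dimension at most $j+1$.
\end{Cor}
\begin{proof}
On a $(j+1)$-point $S$, both sides lie over the connected space $Z(S)$. By Lemma \ref{fibseq}, the induced map on fibers is $F_j(S)\to\B F_j(S)$, which is an equivalence by Proposition \ref{Fj}.
\end{proof}

\section{Vector bundles on real affine varieties}\label{S4}

In this section, $X$ is a smooth real affine variety of dimension $d$, and $K_i:=K(\Z(i),2i)=\Omega^\infty\Sigma^{2i,i}\HZ$. Theorem \ref{loops} gives $\pi_m\B K_i(X)\cong H^{2i-m,i}_\Br(X)$.

\subsection{Classifying spaces}

The $C_2$-space $\Be\,\BGL_r$ is the bar construction on $GL_r(\C)$ with its conjugation action. It classifies Real bundles in the sense of Atiyah, and its fixed points classify real bundles. On the algebraic side, we use affine representability in the following form.

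\begin{Lemma}\label{rep}
The map from the groupoid of rank $r$ bundles on $X$ to $\BGL_r(X)$ is bijective on $\pi_0$, and surjective on $\pi_1$ at every base point.
\end{Lemma}
\begin{proof}
By \cite[\S5]{AHW}, $\BGL_r(X)$ is the realization of the simplicial groupoid of rank $r$ bundles on $X\times\Delta^\bullet$. By Lindel's theorem, all these bundles are pulled back from $X$. So $\BGL_r(X)\simeq\coprod_VB|\mathsf{Aut}(V\times\Delta^\bullet)|$, where $V$ runs over isomorphism classes. The fundamental group at $V$ is a quotient of $\mathsf{Aut}(V)$.
\end{proof}

For $j\geq2$, put $Q_j:=\fib(c_j:\BGL_j\to K_j)$. This space is connected, since $K_j$ is simply connected. The map $\BGL_{j-1}\to\BGL_j$ has fiber $\A^j\smallsetminus0$, and its cofiber is the Thom space of the universal bundle. The Thom class extends $c_j$ over this cofiber, and so defines a lift
\begin{equation}\label{lift}
\BGL_{j-1}\longrightarrow Q_j.
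\end{equation}
Over the base point, the Thom class is the fundamental class of $\Sigma(\A^j\smallsetminus0)$. Hence the fiber of \eqref{lift} is $F_j$.

\subsection{The splitting problem}

Let $V$ be a bundle of rank $r\geq2$. Let $N(V)$ and $N^{\mathsf{top}}(V)$ be the spaces of nullhomotopies of $c_r(V)$ in $K_r(X)$ and in $\B K_r(X)$. When they are nonempty, their sets of components are torsors under $H^{2r-1,r}(X)$ and $H^{2r-1,r}_\Br(X)$ respectively.

A nowhere vanishing Real section $s$ of $V(\C)$ is a lift of $V(\C)$ to $\B\BGL_{r-1}(X)$. Through \eqref{lift}, it defines a point $\nu_s\in N^{\mathsf{top}}(V)$. If $c_r(V)=0$, choose $\nu\in N(V)$ and put
$$\delta(V,s):=[\nu_s-\Be(\nu)]\in\coker\big(H^{2r-1,r}(X)\to H^{2r-1,r}_\Br(X)\big).$$
This class does not depend on $\nu$.

\begin{thm}\label{split}
Let $V$ have rank $r\geq\max(d-1,2)$. A nowhere vanishing Real section $s$ of $V(\C)$ is homotopic, through such sections, to a nowhere vanishing algebraic section if and only if $c_r(V)=0$ and $\delta(V,s)=0$. In particular, $V$ splits off $\OO_X$ if and only if $c_r(V)=0$ and $\delta(V,s)=0$ for some $s$. Moreover:
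\begin{enumerate}[label=(\roman*)]
\item Unless $(d,r)=(3,2)$, restriction to $X(\R)$ is a bijection from homotopy classes of nowhere vanishing Real sections of $V(\C)$ to homotopy classes of nowhere vanishing sections of $V(\R)$.
\item If $r=d-1$ and $d\geq4$, then $H^{2r-1,r}_\Br(X)\cong H^{d-2}(X(\R);\Z/2)\oplus H^d(X(\R);\Z/2)$.
\item If $r\geq d$, then the group containing $\delta(V,s)$ is zero.
\end{enumerate}
\end{thm}
\begin{proof}
Let $L(V)$ and $L^{\mathsf{top}}(V)$ be the spaces of lifts of $V$ to $\BGL_{r-1}(X)$ and to $\B\BGL_{r-1}(X)$. As $d\leq r+1$, Corollary \ref{cart} applies to \eqref{lift} with $j=r$ and $U=X$. Take fibers over $V\in\BGL_r(X)$ and over its realization. Using Lemma \ref{fibseq} to identify the fiber of $\B Q_r\to\B\BGL_r$, we obtain
$$L(V)\simeq N(V)\times_{N^{\mathsf{top}}(V)}L^{\mathsf{top}}(V).$$
So the component of $s$ comes from $L(V)$ if and only if the component of $\nu_s$ comes from $N(V)$. This means exactly that $c_r(V)=0$ and $\delta(V,s)=0$. By Lemma \ref{rep}, every component of $L(V)$ contains a point given by an isomorphism $V'\oplus\OO_X\cong V$. This proves the main assertion.

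For (i), the hypotheses imply $2r\geq d+2$. By Lemma \ref{cells}, $X(\C)$ is obtained from $X(\R)$, up to homotopy, by attaching free cells of dimension at most $d$. Since $\C^r\smallsetminus0$ is $(2r-2)$-connected, the space of extensions of a given section of $V(\R)$ is nonempty and connected.

Item (ii) is Lemma \ref{geom}. For (iii), the cokernel is finite by the same lemma. It also embeds in $\pi_0(\D\Sigma^{2r,r}\HZ)(X)$, which is a $\Q$-vector space by Theorem \ref{stable}.
\end{proof}

Items (i) and (iii) recover the known criterion in rank $d$ \cite{BDM,AFL}.

\subsection{The classification and cancellation problems}

Fix $r\geq1$ and $n\geq\max(r+1,d+2)$, and put
$$K:=\prod_{r<i\leq n}K_i,\qquad T:=\BGL_n(X)\times_{\B\BGL_n(X)}\B\BGL_r(X).$$
A point of $T$ is a bundle of rank $n$ together with a topological reduction to rank $r$. The reduction trivializes the realizations of the Chern classes $c_i$ with $i>r$. The next proposition describes algebraic bundles in these terms, down to rank $d-2$.

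\begin{Prop}\label{fibT}
If $r\geq d-2$, there is a fiber sequence $\BGL_r(X)\to T\to\D K(X)$. The composite $T\to\D K(X)\to K(X)$ is given by the Chern classes $c_{r+1},\dots,c_n$ of the bundle of rank $n$.
\end{Prop}
\begin{proof}
Choose maps $c_i:\BGL_n\to K_i$ and restrict them to each $\BGL_j$. For $r\leq j\leq n$, put
$$P_j:=\fib\Big(\BGL_j\to\prod_{r<i\leq j}K_i\Big).$$
These spaces are connected, and $P_r=\BGL_r$. For $j>r$, pulling back \eqref{lift} along $P_j\to Q_j$ gives a map $P_{j-1}\to P_j$ with fiber $F_j$. As $d\leq r+2\leq j+1$, Corollary \ref{cart} applies to each of these maps. Pasting the resulting Cartesian squares gives
$$\BGL_r(X)\simeq P_n(X)\times_{\B P_n(X)}\B\BGL_r(X).$$
Now $P_n=\fib(\BGL_n\to K)$, and $\B P_n=\fib(\B\BGL_n\to\B K)$ by Lemma \ref{fibseq}. Commuting the limits identifies the right-hand side with the fiber of $T\to K(X)\times_{\B K(X)}*=\D K(X)$.
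\end{proof}

\begin{Def}
A \emph{reduction datum} is a triple $(W,V_0,\varphi)$ consisting of an algebraic bundle $W$ of rank $n$ on $X$, a real topological bundle $V_0$ of rank $r$ on $X(\R)$, and an isomorphism $\varphi:W(\R)\cong V_0\oplus\R^{n-r}$. Two data are \emph{equivalent} if there are an algebraic isomorphism $W\cong W'$ and a topological isomorphism $V_0\cong V_0'$ carrying $\varphi$ to an isomorphism isotopic to $\varphi'$.
\end{Def}

\begin{thm}\label{class}
Let $r\geq\max(d-1,2)$. The assignment
$$V\longmapsto(V\oplus\OO^{n-r},\ V(\R),\ \mathsf{id})$$
is a bijection from isomorphism classes of rank $r$ bundles on $X$ to equivalence classes of reduction data with $c_i(W)=0$ for all $i>r$.
\end{thm}
\begin{proof}
\textbf{Step 1:} \emph{$\pi_0T$ is the set of equivalence classes of reduction data.} Restriction to the real locus gives a map
$$T\longrightarrow T':=\BGL_n(X)\times_{\Map(X(\R),BGL_n(\R))}\Map(X(\R),BGL_r(\R)).$$
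Its fibers are spaces of extensions of a reduction over free cells of dimension at most $d$, by Lemma \ref{cells}. Since $U(n)/U(r)$ is $2r$-connected and $2r\geq d$, these fibers are nonempty and connected. So $\pi_0T\cong\pi_0T'$, and Lemma \ref{rep} identifies $\pi_0T'$ as claimed.

\step{2}{The low homotopy groups of $\D K(X)$.} Every index $i>r$ satisfies $i\geq d$ and $2i-2>d$. By the first inequality and Theorems \ref{stable} and \ref{loops}, the groups $\pi_m\D K(X)$ are $\Q$-vector spaces for $m\geq0$. By the second inequality and Lemma \ref{geom}, $\pi_1\B K(X)$ and $\pi_2\B K(X)$ are finite. The long exact sequence then shows the following.
\begin{itemize}
\item The group $\pi_0\D K(X)$ injects into $\bigoplus_{r<i\leq n}\CH^i(X)$.
\item The group $\Lambda:=\pi_1\D K(X)$ is a subgroup of finite index in $A:=\bigoplus_{r<i\leq n}H^{2i-1,i}(X)$. In particular, $\Lambda\cong A\otimes\Q$.
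\end{itemize}
By the first point and Proposition \ref{fibT}, the image of $\pi_0\BGL_r(X)\to\pi_0T$ consists of the data with $c_i(W)=0$ for all $i>r$. To prove injectivity, it remains to show that $\pi_1(T,V)\to\Lambda$ is surjective for every bundle $V$ of rank $r$.

\step{3}{Constructing loops in $T$.} The fiber of $\BGL_n\to\BGL$ is $(n-1)$-connected, and $n\geq d+2$. So the fundamental group of $\BGL_n(X)$ at $V\oplus\OO^{n-r}$ is the algebraic K-group $\mathsf{K}_1(X)$. The Chern classes give a homomorphism $c:\mathsf{K}_1(X)\to A$.

Put $q=r+1\geq d$ and $G:=\pi_1(\Sigma^{2q,q}\kgl)(X)$. Bott periodicity gives a map $G\to\mathsf{K}_1(X)$. Let $G_0$ be the kernel of
$$G\longrightarrow\pi_1(\B\Sigma^{2q,q}\kgl)(X).$$
By Theorem \ref{stable}, $G_0$ is a quotient of a $\Q$-vector space, so it is divisible. By Lemma \ref{geom}, it has finite index in $G$.

Since $X(\C)$ is a finite $C_2$-complex, each fundamental group of $\B\BGL_n(X)$ is an iterated extension of finitely many finitely generated abelian groups. The divisible group $G_0$ maps trivially to such a group. So the loops in $\BGL_n(X)$ that come from $G_0$ lift to loops in $T$ based at $V$. The image of $\pi_1(T,V)\to\Lambda\subseteq A$ therefore contains $c(G_0)$. This subgroup is divisible, hence a $\Q$-subspace of $\Lambda$. It is now enough to show that $c:G\otimes\Q\to A\otimes\Q$ is surjective.

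\step{4}{The rational computation.} The Chern character gives $\kgl_\Q\simeq\bigoplus_{m\geq0}\Sigma^{2m,m}\mathsf{H}\Q$; see \cite{Ri}. Hence
$$G\otimes\Q\cong\bigoplus_{i>r}H^{2i-1,i}(X)\otimes\Q.$$
View $\alpha\in\mathsf{K}_1(X)$ as a K-theory class on $S^1\wedge X_+$. Products of reduced classes vanish on a suspension, so Newton's identities give $c_m(\alpha)=(-1)^{m-1}(m-1)!\,\mathsf{ch}_m(\alpha)$. The loop defined by $\alpha$ corresponds to the class $V+\alpha$ on $S^1\times X$. By the Whitney formula, the $i$-th component of $c(\alpha)$ is
$$\sum_{m=1}^{i}(-1)^{m-1}(m-1)!\;c_{i-m}(V)\,\mathsf{ch}_m(\alpha).$$
For $\alpha\in G\otimes\Q$, the terms with $m\leq r$ vanish, while the classes $\mathsf{ch}_m(\alpha)$ with $m>r$ can be prescribed arbitrarily. The system is triangular with invertible diagonal entries, so $c$ is rationally surjective.
\end{proof}

\begin{Cor}\label{cancel}
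Let $r\geq\max(d-1,2)$.
\begin{enumerate}[label=(\roman*)]
\item Bundles $V,V'$ of rank $r$ are isomorphic if and only if, for some $m$, there is an isomorphism $V\oplus\OO^m\cong V'\oplus\OO^m$ whose restriction to $X(\R)$ is isotopic to $\psi\oplus\mathsf{id}$ for a topological isomorphism $\psi:V(\R)\cong V'(\R)$.
\item Isomorphism classes of stably trivial bundles of rank $r$ correspond bijectively to the orbits of $\mathsf{K}_1(X)$ on $[X(\R),O(n)/O(r)]$.
\end{enumerate}
\end{Cor}
\begin{proof}
The condition in (i) persists when $m$ is increased, so (i) is the injectivity in Theorem \ref{class} for large $n$. For (ii), a stably trivial bundle of rank $n$ is trivial, as $n>d$. The components of $T'$ lying over the trivial bundle are the orbits of $\pi_1\BGL_n(X)=\mathsf{K}_1(X)$ on the components of the fiber $\Map(X(\R),O(n)/O(r))$.
\end{proof}

\begin{Question}
Does Theorem \ref{main} extend to weight $q=1$, or to spaces with nontrivial fundamental sheaf such as $\mathbb{P}^1\vee\mathbb{P}^1$? Our method does not apply to these cases, since they lie outside the range of Theorem \ref{freud}.
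\end{Question}

\section*{Index of notation}

\begin{center}
\begin{tabular}{lll}
$\Be$, $\Be_*$ & Equivariant Betti realization and its right adjoint & \S1.2\\
$\B$, $\D$ & The functor $\Be_*\Be$, and the fiber of $\mathsf{id}\to\B$ & \S1.2\\
$\delta(V,s)$ & Obstruction to making the section $s$ algebraic & \S4.2\\
$F_j$ & Fiber of $\A^j\smallsetminus0\to K(\Z(j),2j-1)$ & \S3.3\\
$H^{p,i}_\Br$ & Bredon cohomology of the complex points & \S1.2\\
$K_i$, $Q_i$ & The space $K(\Z(i),2i)$, and the fiber of $c_i:\BGL_i\to K_i$ & \S4\\
$O(S^{p,q})$, $\W_q(c)$ & Weakly cellular spaces, and their loop spaces & \S1.1\\
$\rR$, $\rC$ & Real and complex Betti realization & Introduction\\
$|-|_K$, $\theta_K$ & Realization of presheaves of spectra, and its comparison map & \S2.2
\end{tabular}
\end{center}

\end{document}
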